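\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Av}{{\mathbf{E}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\NN}{{\mathcal{N}}}
\newcommand{\st}{^{\star}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Brown Measure for Homogeneous Random Matrices]
{Convergence to the Brown Measure for Homogeneous Random Matrices}
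\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalue distribution of a random matrix with
independent, regularly distributed entries converges to the Brown measure
of its $\star$--limit whenever the law of the matrix is invariant under a
transitive group of permutations. No further condition is put on the
structure of the mean, and one random entry per row suffices. This gives
the limiting spectrum of the Hatano--Nelson model in every dimension.
For arbitrary matrices with a random diagonal we show that diagonal
similarities are the only obstruction to convergence, and we deduce the
amoeba formula for disordered systems with open boundary conditions.
The proofs rest on an averaging principle for minors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenvalues and Brown measure}

\subsubsection{Finite matrices}
Let $x\in\M_n(\C)$ have eigenvalues $\lambda_1,\dots,\lambda_n$ and put
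$\mu_x=\frac1n\sum\delta_{\lambda_i}$. With $\tr$ denoting the normalized
trace,
\begin{equation}\label{eq:potential}
\int\log|z-\lambda|\,d\mu_x(\lambda)=\tfrac12\tr\log\big[(x-z)\st(x-z)\big].
\end{equation}
The right--hand side makes sense in any von Neumann algebra with a
tracial state, and there (\ref{eq:potential}) defines the Brown measure
$\mu_x$ \cite{Brown}. Since the logarithm is singular at zero, convergence
of $\star$--moments does not imply convergence of Brown measures.

\subsubsection{Reasonable sequences}
\'Sniady and Speicher \cite{SnSp} closed their study of invariant
subspaces of $R$--diagonal operators by asking which sequences of random
matrices are ``reasonable'' in this respect. We take their word as a
definition: a sequence $X_n$ which converges in $\star$--distribution to
$x$ is {\bf reasonable} if $\mu_{X_n}\to\mu_x$ weakly, almost surely.

Convergence to the Brown measure is known for matrices with independent
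identically distributed entries (see \cite{BC}), for dense variance
profiles \cite{CHNR} and biinvariant ensembles \cite{GKZ} under suitable
hypotheses, for sparse Bernoulli matrices \cite{SSS}, and for polynomials
in Ginibre, GUE and Wigner matrices \cite{CGH,Han1,CKMYZ,Han2}. It can be
enforced by adding a small matrix with $n^2$ independent entries
\cite{Sniady,BPZ}. In all these models the randomness can connect a given
index with a great many others.

Local randomness behaves differently. Let $V$ be diagonal, with
independent entries uniform on $[-\frac12,\frac12]$, and add to it either
the nilpotent shift or the cyclic shift. The two sums differ in one entry
and have the same limit, whose spectrum lies in $\{|z|\geq\frac12\}$.
The eigenvalues of the first sum are the entries of $V$, so that sequence
is not reasonable. The second one is. We shall see that its symmetry
alone accounts for this.

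\subsubsection{Homogeneous matrices}
Call a random matrix {\bf homogeneous} if its law is invariant under
conjugation by a transitive group of permutation matrices. Our main
result is that \emph{homogeneous matrices with independent, regularly
distributed entries are reasonable}.

To give a concrete case, let $X=(a_{ij}+\sqrt{s_{ij}}\,\zeta_{ij})$ be
homogeneous, where $\sum_j s_{ij}=1$ and the $\zeta_{ij}$ are independent
copies of a centered real or complex variable $\zeta$ with variance one
and bounded density. We prove that for small $\eps$
\begin{equation}\label{eq:intro}
\E\tr\log\big(1+\eps^2(X\st X)^{-1}\big)\leq
C\,\frac{\log\log(1/\eps)}{\log(1/\eps)},
\end{equation}
where $C$ depends only on the law of $\zeta$. In particular, it does not
depend on the size, the group, the means $a_{ij}$ or the variances
$s_{ij}$. Estimate (\ref{eq:intro}) is the uniform integrability needed to
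pass to the limit in (\ref{eq:potential}).

\subsection{Applications}

\subsubsection{The Hatano--Nelson model}
Let $a$ be a convolution operator of finite range on $\Z^d$ and let $v$ be
an independent identically distributed potential. The operator $a+v$,
with $a$ not selfadjoint, is the model of Hatano and Nelson \cite{HN}.
For $d=1$ and nearest neighbour hopping its limiting eigenvalue
distribution was found by Goldsheid and Khoruzhenko \cite{GK} by means of
transfer matrices. To our knowledge the problem was open for $d\geq2$.
We show that on discrete tori the limit is the Brown measure of $a+v$, in
every dimension and at every nonzero strength of a H\"older continuous
disorder. The same holds for finite quotients of any finitely generated
residually finite group.

\subsubsection{Open boundary conditions}
If $a+v$ is restricted to a large box, the limit is in general not the
Brown measure. For $d=1$ and $v=0$ it was determined by Schmidt, Spitzer
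and Hirschman \cite{SchSp,Hirschman}. For $d\geq2$, Wang, Song and Wang
\cite{WSW} proposed, on heuristic and numerical grounds, that for a
generic shape or weak disorder the logarithmic potential of the limit is
\begin{equation}\label{eq:amoeba}
\inf_{\chi\in\R^d}\int_{[0,2\pi]^d}
\log\Big|\sum_g a_g e^{\langle g,\chi\rangle+i\langle g,\theta\rangle}-z\Big|
\frac{d\theta}{(2\pi)^d}.
\end{equation}
This is known as the amoeba formula. For irreducible hopping we prove an
exact version of it at every strength of disorder, with $\Z^d$ replaced by
any finitely generated amenable group. Formula (\ref{eq:amoeba}) is the
limit of vanishing rotation invariant disorder. We make no claim about
deterministic matrices on generic shapes.

\subsection{Results and methods}
Convergence of eigenvalues is usually proved by bounding the least
singular value and estimating the resolvent near zero. We estimate
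instead the expected logarithm of each minor of $X^{-1}$, and we need no
information about the limit operator.

Section \ref{sec:prelim} collects the known facts which we use. The
essential one is an inequality for stable polynomials due to Anari and
Oveis Gharan \cite{AO}; see also Straszak and Vishnoi \cite{StV}. It
descends from Gurvits' proof of the van der Waerden bound \cite{Gurvits}.

In Section \ref{sec:noise} we define regular noise and prove two
elementary estimates. The first is close to Barvinok's row--by--row bound
for random determinants \cite{Barvinok} and to the fractional moment bound
of Aizenman and Molchanov \cite{AM}.

Section \ref{sec:averaging} contains the key step,
Theorem \ref{theo:averaging}: an average of logarithms of minors of
$X^{-1}$ is controlled by the frequencies with which single rows and
columns occur in it. Under a transitive group these frequencies can be
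made constant.

In Section \ref{sec:main} we prove (\ref{eq:intro}) and the convergence to
the Brown measure (Theorems \ref{theo:estimate} and \ref{theo:main}). We
also treat upper triangular forms and Gaussian Toeplitz matrices. The
closest analogue known to us is combinatorial: the entropy of perfect
matchings is determined by local structure for vertex--transitive
bipartite graphs \cite{Csikvari}, but not for all regular bipartite graphs
\cite{ACFK}.

In Section \ref{sec:diagonal} we drop homogeneity. We characterize the
reasonable sequences with a random diagonal, show that expanders give such
sequences, and prove the amoeba formula.

Section \ref{sec:discrete} discusses distributions with atoms, which our
results do not cover.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Determinants}

\subsubsection{Notation}
Let $\NN$ be a von Neumann algebra with a faithful normal tracial state
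$\phi$; for matrices we take $\phi=\tr$. For $\eps\geq0$ put
$$\ell_\eps(x)=\tfrac12\phi\big(\log(x\st x+\eps^2)\big).$$
As $\eps\downarrow0$ this decreases to $\ell_0(x)$, the logarithm of the
Fuglede--Kadison determinant. The Brown measure $\mu_x$ is the probability
measure with logarithmic potential $z\mapsto\ell_0(x-z)$.

We have $\ell_0(xy)=\ell_0(x)+\ell_0(y)$. The Brown measure of a block
triangular operator is the average of the Brown measures of its diagonal
blocks, weighted by the traces of the blocks. All this extends to
affiliated operators with $\phi(\log^+|x|)<\infty$ \cite{Brown,HS1}.

Compression decreases singular values, so for projections $p,q$
\begin{equation}\label{eq:compression}
\ell_\eps(pxq)\leq\ell_\eps(x).
\end{equation}
If $x=x(\lambda)\in\NN$ depends holomorphically on $\lambda$ and $\eps>0$,
then $\ell_\eps(x)$ is subharmonic in $\lambda$, since
\begin{equation}\label{eq:subharmonic}
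\partial\bar\partial\,\ell_\eps(x)=\tfrac{\eps^2}{2}\,
\phi\big((x\st x+\eps^2)^{-1}(x')\st(xx\st+\eps^2)^{-1}x'\big)\geq0 .
\end{equation}

\subsubsection{Convergence}
Let $X_n$ be random $n\times n$ matrices, where $n$ runs through an
infinite set of integers. We say that $X_n$ \emph{converges in
$\star$--distribution} to an operator $x$ affiliated with $\NN$ if
$\sup_n\E\tr|X_n|^\beta<\infty$ for some $\beta>0$ and, for every
$z\in\C$, the mean spectral distribution of $|X_n-z|$ converges weakly to
that of $|x-z|$. For bounded $x$ this follows from convergence of the
expected $\star$--moments. It implies that
$\E\ell_\eps(X_n-z)\to\ell_\eps(x-z)$ for $\eps>0$, and hence that
\begin{equation}\label{eq:usc}
\limsup_n\E\ell_0(X_n-z)\leq\ell_0(x-z).
\end{equation}

The following lemma is standard.

\begin{lemma}\label{lem:potentials}
Let $\mu_n,\mu$ be probability measures on $\C$ which integrate
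$\log(1+|\lambda|)$, with logarithmic potentials $u_n,u$. If $u_n\to u$
almost everywhere, then $\mu_n\to\mu$ weakly. If the $\mu_n$ are supported
in a fixed disc, then any almost everywhere limit of $u_n$ agrees almost
everywhere with the potential of a probability measure.
\end{lemma}
\begin{proof}
For large $n$ the $u_n$ are uniformly bounded on some bounded set of
positive area. The mean of $\log|z-\lambda|$ over this set is at least
$\log(1+|\lambda|)-C$, so $\int\log(1+|\lambda|)\,d\mu_n$ is bounded.
Therefore $(u_n)$ is bounded in $L^2_{\rm loc}$ and converges in
$L^1_{\rm loc}$. Taking Laplacians gives the first assertion. For the
second, take a weak limit point of $(\mu_n)$.
\end{proof}

\subsection{Minors and permanents}
By a \emph{pair} $(I,J)$ we always mean two subsets of
$[n]=\{1,\dots,n\}$ of equal cardinality. We write $Y_{IJ}$ for the
submatrix of $Y$ with rows $I$ and columns $J$. Empty determinants and
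permanents equal $1$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
\det(1+\eps^2Y\st Y)=\sum_{(I,J)}\eps^{2|I|}\,|\det Y_{JI}|^2 .
\end{equation}

\begin{lemma}\label{lem:permanent}
If $S$ is a doubly stochastic $n\times n$ matrix and $0\leq k\leq n$, then
there is a pair with $|I|=k$ and $\per S_{IJ}\geq e^{-k}\binom nk^{-1}$.
\end{lemma}
\begin{proof}
Put $c_m=m!/m^m$ and $c_0=1$, so that $c_m\geq c_{m-1}/e$. By the van der
Waerden bound (see \cite{Gurvits}), a doubly stochastic $n\times n$ matrix
has permanent at least $c_n$. This settles the case $k=n$.

For $k<n$ fix $I$ and replace each row outside $I$ by the average of these
rows. The new matrix is doubly stochastic, and its new entries are at most
$1/(n-k)$. Expanding its permanent along the rows $I$ gives
$c_n\leq c_{n-k}\sum_J\per S_{IJ}$.
\end{proof}

\subsection{Stable polynomials}
A polynomial is \emph{stable} if it does not vanish when all its variables
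lie in the open upper half--plane. Write $x^B=\prod_{u\in B}x_u$ and
$\eta(\gamma)=-\gamma\log\gamma-(1-\gamma)\log(1-\gamma)$.

\begin{theorem}[Anari and Oveis Gharan \cite{AO}]\label{theo:AO}
Let $p=\sum_{B\subseteq[m]}p_Bx^B$ and $q=\sum_{B\subseteq[m]}q_Bx^B$ be
stable polynomials with nonnegative coefficients. For every
$\gamma\in[0,1]^m$,
$$\sum_Bp_Bq_B\geq e^{-\sum_u\eta(\gamma_u)}\,
\inf_{x>0}\frac{p(x)}{\prod x_u^{\gamma_u}}\;
\inf_{x>0}\frac{q(x)}{\prod x_u^{\gamma_u}} .$$
\end{theorem}

We use it in the following form. Suppose that $B,B'$ are random subsets of
$[m]$, each of which contains $u$ with probability $\gamma_u$. We denote
averages over such auxiliary random sets by $\Av$, keeping $\E$ for the
random matrix. Averaging the inequality
$\log p(x)\geq\log p_B+\sum_{u\in B}\log x_u$, and its analogue for $q$,
we obtain
\begin{equation}\label{eq:AO}
\log\sum_Dp_Dq_D\geq\Av\log p_B+\Av\log q_{B'}-\sum_u\eta(\gamma_u).
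\end{equation}
The laws of $B$ and $B'$ may well have disjoint supports.

\section{Regular noise}
\label{sec:noise}

\subsection{Definition and examples}

\begin{definition}
Let $0<\alpha\leq\frac12$, $K\geq1$, and let $S=(s_{ij})$ be doubly
stochastic. A random matrix $\Xi=(\xi_{ij})$ is an
\emph{$(\alpha,K)$--regular noise with profile $S$} if its rows are
independent and, for every $i$ and all $c_0,\dots,c_n\in\C$ with
$|c_0|^2+\sum_js_{ij}|c_j|^2=1$,
\begin{equation}\label{eq:regular}
\E\Big|c_0+\sum_jc_j\xi_{ij}\Big|^{\pm2\alpha}\leq K .
\end{equation}

Let $A$ be a deterministic matrix. We call $X=A+\Xi$ \emph{homogeneous} if
conjugation by some transitive group of permutation matrices preserves $S$
and the law of $X$.
\end{definition}

Condition (\ref{eq:regular}) forces $\xi_{ij}=0$ when $s_{ij}=0$. In
particular, a noise whose profile is the identity matrix is diagonal; we
call it a \emph{diagonal noise}. Multiplying a regular noise by a nonzero
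constant changes only $K$. If $X$ is homogeneous, then so is $X-z$.

\begin{lemma}\label{lem:examples}
Let $\xi_{ij}=\sqrt{s_{ij}}\,\zeta_{ij}$ with independent $\zeta_{ij}$.
In each of the following cases $\Xi$ is regular, with constants depending
only on $b$ and $\beta$.
\begin{enumerate}
\item The $\zeta_{ij}$ are centered, of variance at most $1$, and have
densities bounded by $b$, either all on $\R$ or all on $\C$.
\item Each row of $S$ has at most $b$ nonzero entries, and each
$\zeta=\zeta_{ij}$ satisfies, for a fixed $\beta\in(0,1]$,
\begin{equation}\label{eq:holder}
\PP(|\zeta-c|\leq t)+\PP(|\zeta|\geq1/t)\leq b\,t^\beta
\qquad(c\in\C,\ t>0).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We first check that every sum $\zeta=\sum_jd_j\zeta_{ij}$, taken over $j$
with $s_{ij}>0$ and with $\sum|d_j|^2=1$, satisfies (\ref{eq:holder}) with
a larger $b$. In case (2), condition on all terms except the one with the
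largest coefficient, and use a union bound for the tail.

In case (1) take $\beta=1$. The tail is bounded by Chebyshev's inequality.
For the other term use the inequality
$m(\sum Z_j)^{-2/d}\geq e^{-1}\sum m(Z_j)^{-2/d}$ of \cite{BCh}, where the
$Z_j$ are independent vectors in $\R^d$ and $m$ is the supremum of the
density. For real $\zeta_{ij}$ apply it to the real or to the imaginary
part of $\zeta$.

The variable in (\ref{eq:regular}) has the form $c_0+\sigma\zeta$ with
$|c_0|^2+\sigma^2=1$. Let $t\leq\frac14$. The event
$|c_0+\sigma\zeta|\leq t$ confines $\zeta$ to a disc of radius $\sqrt t$
if $\sigma\geq\sqrt t$, and forces $|\zeta|\geq1/(2\sqrt t)$ otherwise.
Its probability is thus $O(t^{\beta/2})$, and (\ref{eq:regular}) holds
with $\alpha=\beta/8$.
\end{proof}

\subsection{Negative moments and concentration}
Fix a regular noise $\Xi$. Until Section \ref{sec:diagonal}, the letter
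$C$ denotes constants which depend only on $\alpha$ and $K$.

A polynomial in the entries of the rows $i\in I$ is \emph{row--affine} if
it is affine in each of these rows. For such a polynomial we write
$$P=\sum_\pi c_\pi\prod_{i\in\operatorname{dom}\pi}\xi_{i\pi(i)},\qquad
\|P\|^2=\sum_\pi|c_\pi|^2\prod_{i\in\operatorname{dom}\pi}s_{i\pi(i)},$$
where $\pi$ runs over the maps from subsets of $I$ to $[n]$. If $\|P\|=0$,
then $P=0$ almost surely. Every minor of $A+\Xi$ is row--affine.

\begin{lemma}\label{lem:negative}
If $\|P\|>0$, then $\E|P|^{-2\alpha}\leq K^{|I|}\|P\|^{-2\alpha}$.
\end{lemma}
\begin{proof}
We use induction on $|I|$ and assume that $\|P\|=1$. Fixing the value of
one row turns $P$ into a polynomial $P'$ in the others. Almost surely
$\|P'\|^2=\sum_m\rho_m|L_m|^2$, where $\rho_m\geq0$, $\sum\rho_m=1$, and
the $L_m$ are affine functions of the fixed row, normalized as in
(\ref{eq:regular}). By the inductive hypothesis and convexity,
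$$\E|P|^{-2\alpha}\leq K^{|I|-1}\E\|P'\|^{-2\alpha}
\leq K^{|I|-1}\sum_m\rho_m\E|L_m|^{-2\alpha}\leq K^{|I|}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:concentration}
If $\|P\|>0$, then $f=\log|P|^2$ is integrable and
$$\E e^{\theta(f-\E f)}\leq e^{C\theta^2n}
\qquad\text{for }|\theta|\leq\alpha/2 .$$
\end{lemma}
\begin{proof}
Both $\E|P|^{2\alpha}$ and $\E|P|^{-2\alpha}$ are finite, so $f$ is
integrable. Let $\E_i$ denote integration over row $i$. With the other
rows fixed, $f$ differs by a constant from $g=\log|L|^2$, where $L$ is
normalized as in (\ref{eq:regular}). Since $\E_ie^{\alpha|g|}\leq2K$, we
have $\E_ie^{\alpha|f-\E_if|}\leq4K^2$.

Let $\mathcal F_i$ be generated by the first $i$ rows. The martingale
differences of $f$ are $d_i=\E[f-\E_if\mid\mathcal F_i]$, and Jensen's
inequality gives $\E[e^{\alpha|d_i|}\mid\mathcal F_{i-1}]\leq4K^2$. From
$e^s\leq1+s+s^2e^{|s|}$ we get
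$\E[e^{\theta d_i}\mid\mathcal F_{i-1}]\leq1+C\theta^2$. It remains to
apply this for $i=n,\dots,1$.
\end{proof}

For $X=A+\Xi$ we have $\|\det X\|^2\geq\per S>0$, so $X$ is almost surely
invertible. For a sequence $X_n$ with fixed $\alpha$ and $K$,
Lemma \ref{lem:concentration} and the Borel--Cantelli lemma show that for
each $z$
\begin{equation}\label{eq:selfaveraging}
\ell_0(X_n-z)-\E\ell_0(X_n-z)\to0\qquad\text{almost surely.}
\end{equation}
Combine this with (\ref{eq:usc}), Fubini's theorem and
Lemma \ref{lem:potentials}. We see that such a sequence, if it converges
in $\star$--distribution to $x$, is reasonable as soon as
\begin{equation}\label{eq:goal}
\liminf_n\E\ell_0(X_n-z)\geq\ell_0(x-z)\qquad\text{for all }z\in\C .
\end{equation}

\section{Averaging of minors}
\label{sec:averaging}

In this section $X=A+\Xi$, where $A$ is arbitrary and $\Xi$ is regular
with profile $S$. For a pair $(I,J)$ put
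$$W(I,J)=\big|\det(X^{-1})_{JI}\big|^2=
\frac{|\det X_{I^cJ^c}|^2}{|\det X|^2},\qquad
w(I,J)=\E\log W(I,J).$$
The equality of the two expressions for $W$ is Jacobi's identity. Either
$W(I,J)=0$ almost surely, and then $w(I,J)=-\infty$, or $\log W(I,J)$ is
integrable. Lemma \ref{lem:concentration} and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq:moment}
\E\,W(I,J)^\theta\leq e^{\theta w(I,J)+C\theta^2n}
\qquad(0<\theta\leq\alpha/4).
\end{equation}

\subsection{Minors controlled directly by the noise}
For $0<t\leq1$ let
$$Z_t=\sum_{(I,J)}t^{|I|}\,W(I,J)\per S_{IJ}.$$

\begin{lemma}\label{lem:Z}
For every $I$ we have
$\E\big(\sum_JW(I,J)\per S_{IJ}\big)^\alpha\leq K^{|I|}$. Consequently
$\E\log Z_t\leq Ct^\alpha n$.
\end{lemma}
\begin{proof}
Condition on the rows outside $I$ and regard $P=\det X$ as a polynomial in
the remaining rows of $\Xi$. For a bijection $\pi:I\to J$ its coefficient
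$c_\pi$ equals $\pm\det X_{I^cJ^c}$. Therefore
$$\|P\|^2\geq\sum_J|\det X_{I^cJ^c}|^2\per S_{IJ},$$
and the first claim follows from Lemma \ref{lem:negative}. By
subadditivity of $s\mapsto s^\alpha$ we get
$\E Z_t^\alpha\leq(1+Kt^\alpha)^n$. Jensen's inequality gives the second
claim.
\end{proof}

For a diagonal noise this lemma concerns only the principal minors of
$X^{-1}$, whereas (\ref{eq:CB}) involves all of them. The next theorem
reaches the others.

\subsection{The averaging principle}

\begin{theorem}\label{theo:averaging}
Let $(I,J)$ and $(I',J')$ be random pairs, independent of $X$. Suppose
that every index belongs to $I$ with the same probability as to $I'$, and
to $J$ with the same probability as to $J'$. Then for $0<t\leq1$
$$\Av\,w(I,J)+\Av\log\per S_{I'J'}\leq
3\,\Av|I|\,\log(1/t)+Ct^\alpha n .$$
\end{theorem}
\begin{proof}
We may assume that the left--hand side is finite. Fix an invertible
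realization of $X$ and consider two polynomials in the $2n$ variables
$x_i,y_j$:
$$p=\sum_{(I,J)}W(I,J)\,x^Iy^{J^c},\qquad
q=\sum_{(I,J)}t^{|I|}\per S_{IJ}\;x^Iy^{J^c}.$$

{\bf Stability of $p$.}
The Cauchy--Binet formula for the $n\times2n$ matrix $[\,1\ \ X\,]$ gives
$$|\det X|^2\,p=\det\big(\diag(x)+X\diag(y)X\st\big).$$
If all variables lie in the upper half--plane, the matrix on the right has
positive definite imaginary part and is invertible.

{\bf Stability of $q$.}
This is a case of the Heilmann--Lieb theorem \cite{HL}, and we recall the
argument. We have
$$q=\prod_i\Big(1+tx_i\sum_js_{ij}\frac{\partial}{\partial y_j}\Big)
\,y_1\cdots y_n .$$
Suppose that $g$ is stable and that all variables lie in the upper
half--plane. Factoring $g$ in $y_j$ shows that
$\operatorname{Im}(\partial_{y_j}g/g)\leq0$. Hence
$x_i^{-1}+t\sum_js_{ij}\partial_{y_j}g/g$ has negative imaginary part and
does not vanish. So each operator in the product preserves stability.

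{\bf Conclusion.}
The sum of products of corresponding coefficients of $p$ and $q$ is $Z_t$.
Apply (\ref{eq:AO}) to the random sets $B=I\sqcup J^c$ and
$B'=I'\sqcup(J')^c$. Since
$$\eta(1-\gamma)=\eta(\gamma)\leq\gamma\log(1/t)+\log(1+t),$$
the entropy term is at most $2\,\Av|I|\log(1/t)+2tn$. As
$\Av|I'|=\Av|I|$, we obtain
$$\log Z_t\geq\Av\log W(I,J)+\Av\log\per S_{I'J'}
-3\,\Av|I|\log(1/t)-2tn .$$
Take the expectation over $X$ and use Lemma \ref{lem:Z}.
\end{proof}

\subsection{Bounds for individual minors}
We identify $h\in\R^n$ with the corresponding diagonal matrix and write
$h(I)=\sum_{i\in I}h_i$.

\begin{lemma}\label{lem:individual}
Let $0<t\leq1/e$. The inequalities
\begin{equation}\label{eq:individual}
w(I,J)+2h(J)-2h(I)\leq5|I|\log(1/t)+Ct^\alpha n
\end{equation}
hold simultaneously for all pairs $(I,J)$
\begin{enumerate}
\item with $h=0$, if $X$ is homogeneous;
\item with some deterministic $h\in\R^n$, if the noise is diagonal.
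\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $|I|=k$. Since $\binom nk\leq t^{-k}e^{tn}$,
Lemma \ref{lem:permanent} provides a pair $(I',J')$ with $|I'|=k$ and
$$\log\per S_{I'J'}\geq-2k\log(1/t)-tn .$$
Let $g$ be a uniformly distributed element of the symmetry group. By
transitivity, each of the sets $gI,gJ,gI',gJ'$ contains a given index with
probability $k/n$. Neither $w(gI,gJ)$ nor $\per S_{gI',gJ'}$ depends on
$g$. Theorem \ref{theo:averaging} now gives (\ref{eq:individual}).

(2) Put $F(I,J)=w(I,J)-3|I|\log(1/t)$ on the set of pairs with finite $w$.
This set contains the empty pair. Consider a probability distribution on
it for which $\Av(\mathbf 1_J-\mathbf 1_I)=0$ in $\R^n$. We may apply
Theorem \ref{theo:averaging} with $(I',J')=(I,I)$, and $\per S_{II}=1$.
Thus $\Av F\leq Ct^\alpha n$. By linear programming duality, the maximum
of $\Av F$ over all such distributions equals
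$$\min_{h\in\R^n}\max_{(I,J)}\big[F(I,J)+2h(J)-2h(I)\big].\qedhere$$
\end{proof}

\section{The main result}
\label{sec:main}

\subsection{Small singular values}

\begin{theorem}\label{theo:estimate}
There are $C,\eps_0>0$, depending only on $\alpha$ and $K$, with the
following property. Let $X=A+\Xi$, where $A\in\M_n(\C)$ and $\Xi$ is
$(\alpha,K)$--regular. Let $0<\eps\leq\eps_0$ and put
$$\omega(\eps)=C\,\frac{\log\log(1/\eps)}{\log(1/\eps)} .$$
\begin{enumerate}
\item If $X$ is homogeneous, then
$\E\ell_\eps(X)\leq\E\ell_0(X)+\omega(\eps)$.
\item If the noise is diagonal, then there is a deterministic $h\in\R^n$
such that $\E\ell_\eps(e^hXe^{-h})\leq\E\ell_0(X)+\omega(\eps)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $h$ from Lemma \ref{lem:individual} with $t=\eps^{1/5}$, and let
$Y=e^hX^{-1}e^{-h}$. Then
$$2n\big[\ell_\eps(e^hXe^{-h})-\ell_0(X)\big]=\log Q,$$
where, by (\ref{eq:CB}),
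$$Q=\det(1+\eps^2Y\st Y)=\sum_{(I,J)}\eps^{2|I|}\,W(I,J)\,e^{2h(J)-2h(I)} .$$
Let $0<\theta\leq\alpha/4$. Subadditivity of $s\mapsto s^\theta$, together
with (\ref{eq:moment}) and (\ref{eq:individual}), gives
$$\E Q^\theta\leq e^{C\theta\eps^{\alpha/5}n+C\theta^2n}
\sum_{(I,J)}\eps^{\theta|I|}
\leq e^{C\theta\eps^{\alpha/5}n+C\theta^2n}\,(1+\eps^{\theta/2})^{2n}.$$
By Jensen's inequality,
$$\frac1n\E\log Q\leq C\eps^{\alpha/5}+C\theta+\frac2\theta\,\eps^{\theta/2}.$$
Put $L=\log(1/\eps)$ and $\theta=4L^{-1}\log L$, which is admissible for
small $\eps$. Then $\eps^{\theta/2}=L^{-2}$ and the right--hand side is
$O(L^{-1}\log L)$.
\end{proof}

\subsection{Brown measure of homogeneous matrices}

\begin{theorem}\label{theo:main}
Let $X_n=A_n+\Xi_n$ be homogeneous, with $(\alpha,K)$--regular noise for
fixed $\alpha$ and $K$. Suppose that $X_n$ converges in
$\star$--distribution to $x$. Then for every $z\in\C$
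$$\tfrac1n\log|\det(X_n-z)|\to\ell_0(x-z)\qquad\text{almost surely,}$$
and almost surely $\mu_{X_n}$ converges weakly to the Brown measure of $x$.
\end{theorem}
\begin{proof}
Theorem \ref{theo:estimate}, applied to $X_n-z$, gives
$$\liminf_n\E\ell_0(X_n-z)\geq\ell_\eps(x-z)-\omega(\eps).$$
Letting $\eps\to0$ we obtain (\ref{eq:goal}). Both assertions follow, as
explained at the end of Section \ref{sec:noise}.
\end{proof}

\subsection{Upper triangular form}
In \cite{SnSp} it was proposed to derive the convergence of eigenvalues
from the convergence of upper triangular forms. Thanks to a later theorem
of Haagerup and Schultz \cite{HS2}, a routine argument leads in the other
direction.

Their theorem assigns to an element $x$ of a ${\rm II}_1$ factor and a
Borel set $B$ a unique $x$--invariant projection $p_B$ such that the Brown
measures of the two diagonal blocks of $x$ are concentrated on $B$ and on
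$\C\setminus B$, respectively. This projection lies in the von Neumann
algebra generated by $x$.

\begin{lemma}
Let uniformly bounded matrices $x_n$ converge to $x$ in $\star$--moments,
and let $\mu_{x_n}\to\mu_x$. Suppose that $\mu_x(\partial B)=0$, and let
$p_n$ be the orthogonal projection onto the span of the generalized
eigenvectors of $x_n$ with eigenvalues in $B$. Then $(x_n,p_n)$ converges
to $(x,p_B)$ in joint $\star$--moments.
\end{lemma}
\begin{proof}
In any tracial ultraproduct of the matrix algebras, $(x_n)$ is a copy of
$x$ and $(p_n)$ is an invariant projection $p$. Let $\nu_1,\nu_2$ be the
Brown measures of the two diagonal blocks, multiplied by $\phi(p)$ and
$1-\phi(p)$. By the semicontinuity (\ref{eq:usc}), the potential of
$\mu_x|_B$ is at most that of $\nu_1$, and the potential of
$\mu_x|_{\C\setminus B}$ is at most that of $\nu_2$. Since
$\nu_1+\nu_2=\mu_x$, both inequalities are equalities. Hence $p=p_B$.
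\end{proof}

\subsection{Application: Gaussian Toeplitz matrices}
A matrix may become homogeneous only after a change of basis. Let
$T_n=(g_{i-j}/\sqrt n)_{1\leq i,j\leq n}$, where the $g_k$, $k\in\Z$, are
independent standard complex Gaussians.

On $\ell^2(\Z)$ let $v$ be the diagonal operator with independent centered
complex Gaussian entries of variance $2$, and let $p$ be the Fourier
multiplier by $\mathbf 1_{[0,\pi)}$. We use the trace
$\phi(b)=\E\langle b\delta_0,\delta_0\rangle$. The description of the
limit by these operators is taken from the selfadjoint case, treated by
Sen and Vir\'ag \cite{SenVirag}.

\begin{corollary}
Almost surely $\mu_{T_n}$ converges to the Brown measure of $pvp$,
computed in the corner determined by $p$.
\end{corollary}
\begin{proof}
The matrix $T_n$ is a corner of a Gaussian circulant of size $2n$. In the
Fourier basis this circulant becomes a diagonal matrix $V$ with
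independent entries distributed as those of $v$. The projection onto the
corner becomes a circulant $P$ with symbol $\mathbf 1_{[0,\pi)}$. For
$z\neq0$,
$$(-z)^n\det(T_n-z)=\det(VP-z)=\det V\,\det(P-zV^{-1}).$$

The matrix $P-zV^{-1}$ is homogeneous, and its noise is regular by
Lemma \ref{lem:examples}(2). It converges in $\star$--distribution to
$p-zv^{-1}$. Indeed, we may approximate the symbol in $L^2$ by a
trigonometric polynomial and truncate the entries of $V^{-1}$. These
changes are small in normalized Hilbert--Schmidt norm and in normalized
rank, respectively, and after them each expected $\star$--moment equals
its limit for large $n$.

By Theorem \ref{theo:main} and the law of large numbers for
$\log|\det V|$, almost surely
$$\tfrac12\log|z|+\tfrac12\ell_0(T_n-z)\to
\ell_0(v)+\ell_0(p-zv^{-1})=\ell_0(vp-z).$$
The operator $vp$ is block triangular, with diagonal blocks $pvp$ and $0$,
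and $\phi(p)=\frac12$. Lemma \ref{lem:potentials} finishes the proof.
\end{proof}

\section{Matrices with a random diagonal}
\label{sec:diagonal}

Throughout this section $X_n=A_n+V_n$, where the $A_n$ are deterministic
with $\sup_n\|A_n\|<\infty$, and $V_n$ is diagonal. The entries of $V_n$
are independent, with a fixed compactly supported law which satisfies
(\ref{eq:holder}). Examples are the uniform laws on an interval, a circle
or a disc. We no longer assume homogeneity.

\subsection{Characterization of reasonable sequences}
A diagonal similarity leaves the eigenvalues unchanged, but it may improve
the upper bound (\ref{eq:usc}). This is what happens for the nilpotent
shift, and it is the only way in which convergence can fail.

\begin{theorem}\label{theo:criterion}
For all $n$, all $z\in\C$ and $0<\eps\leq\eps_0$,
$$0\leq\inf_{h\in\R^n}\E\ell_\eps\big(e^h(X_n-z)e^{-h}\big)
-\E\ell_0(X_n-z)\leq\omega(\eps).$$
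If $X_n$ converges in $\star$--distribution to $x$, then it is reasonable
if and only if, for all $z\in\C$ and $\eps>0$,
$$\liminf_n\inf_{h\in\R^n}\E\ell_\eps\big(e^h(X_n-z)e^{-h}\big)
\geq\ell_0(x-z).$$
\end{theorem}
\begin{proof}
The first assertion follows from $\ell_\eps\geq\ell_0$ and
Theorem \ref{theo:estimate}(2). It shows that the stated condition is
equivalent to (\ref{eq:goal}), and hence sufficient.

Conversely, if the sequence is reasonable, then $u_n(z)=\E\ell_0(X_n-z)$
converges to $\ell_0(x-z)$ in $L^1_{\rm loc}$. With $Y=(X_n-z)^{-1}$ we
have $\det(1-\zeta Y)=\sum_I(-\zeta)^{|I|}\det Y_{II}$. By
Lemma \ref{lem:Z},
$$\E|\det(1-\zeta Y)|^{2\alpha}\leq(1+K|\zeta|^{2\alpha})^n .$$
Therefore $u_n(z+\zeta)-u_n(z)\leq K|\zeta|^{2\alpha}/(2\alpha)$. So the
$u_n$ are equicontinuous and converge locally uniformly. Two subharmonic
functions which agree almost everywhere are equal, and (\ref{eq:goal})
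follows.
\end{proof}

For sparse matrices, the vector $h$ cannot vary quickly on average.

\begin{lemma}\label{lem:gradient}
Suppose that the number of nonzero entries in the rows and columns of
$A_n=(a_{ij})$ is bounded uniformly in $n$. Fix $z$ and
$0<\eps\leq\eps_0$, and let $h$ be given by
Theorem \ref{theo:estimate}(2) for $X_n-z$. Then
$$\sum_{i\neq j}\log^+\big(|a_{ij}|e^{h_i-h_j}\big)=O(n).$$
\end{lemma}
\begin{proof}
Let $M=(m_{ij})=e^h(X_n-z)e^{-h}$ have at most $d$ nonzero entries in each
row and column. Say that two nonzero positions $(i,j)$ and $(i',j')$
conflict if $m_{ij'}\neq0$ or $m_{i'j}\neq0$. A greedy colouring divides
the nonzero positions into $2d^2$ classes without conflicts. The rows and
columns of one class cut out a submatrix which is diagonal after
reordering. By (\ref{eq:compression}),
$$\frac1n\sum_{i,j}\log^+|m_{ij}|\leq2d^2\big(\ell_\eps(M)-\log\eps\big).$$
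Finally, $\E\ell_\eps(M)\leq\E\ell_0(X_n-z)+\omega(\eps)$, which is
bounded above.
\end{proof}

\subsection{Expanders}

\begin{theorem}
Let $A_n=(a_{ij})$ be sparse as in Lemma \ref{lem:gradient}. Suppose that
there is $c>0$ such that for every $n$ and every $F\subseteq[n]$ at least
$c\min(|F|,n-|F|)$ positions $(i,j)\in F\times F^c$ have $|a_{ij}|\geq c$.
If $X_n$ converges in $\star$--distribution, then it is reasonable.
\end{theorem}
\begin{proof}
Fix $z$ and $\eps$; implied constants may depend on them. Put $X=X_n-z$
and $M=e^hXe^{-h}$, with $h$ as in Lemma \ref{lem:gradient}, normalized to
have median zero. Apply the hypothesis to the sets $F=\{i:h_i>s\}$ and
integrate over $s\in\R$. This gives
$$c\sum_i|h_i|\leq\sum_{|a_{ij}|\geq c}(h_i-h_j)^+=O(n).$$
Let $\delta(r)$ be the proportion of indices with $|h_i|>r$. Since
$\int_0^\infty\delta(r)\,dr=O(1)$, for each $R\geq2$ there is
$r\in[R,R^2]$ with $r\delta(r)=O(1/\log R)$.

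Let $p$ project onto the coordinates with $|h_i|\leq r$, and put
$\eps'=\eps e^{-2r}$. Consider the compressions of $M$ and $X$ to these
coordinates. A minor of the first, obtained by deleting rows $I$ and
columns $J$, equals the corresponding minor of the second multiplied by
$e^{h(J)-h(I)}\geq e^{-2r|I|}$. Hence (\ref{eq:compression}) and
(\ref{eq:CB}) give
$$\ell_\eps(M)\geq\ell_\eps(pMp)\geq\ell_{\eps'}(pXp).$$
The matrix $X-pXp$ has rank at most $2\delta(r)n$. By interlacing,
$$\ell_{\eps'}(X)-\ell_{\eps'}(pXp)\leq
\delta(r)\log\big(1+\|X\|^2/\eps'^2\big)=O(1/\log R).$$
With $\eps''=\eps e^{-2R^2}$, which does not depend on $n$, we obtain
$$\E\ell_{\eps''}(X_n-z)\leq\E\ell_0(X_n-z)+\omega(\eps)+O(1/\log R).$$
Letting $n\to\infty$, then $R\to\infty$, and then $\eps\to0$ gives
(\ref{eq:goal}).
\end{proof}

\subsection{Random operators on groups}

\subsubsection{The limit operator}
Let $\Gamma$ be an infinite group, generated as a semigroup by a finite
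set $\Sigma$ which does not contain the unit $e$. Fix nonzero complex
numbers $a_g$, $g\in\Sigma$. For a homomorphism $\chi:\Gamma\to\R$ define
operators on $\ell^2(\Gamma)$ by
$$a_\chi\delta_y=\sum_{g\in\Sigma}a_ge^{\chi(g)}\delta_{gy},\qquad
x_\chi=a_\chi+v,\qquad x=x_0 .$$
Here $v$ is diagonal, with independent entries distributed as those of
$V_n$.

These random operators are equivariant under right translations. They
belong to the crossed product of the underlying probability space by
$\Gamma$, which carries the trace
$\phi(b)=\E\langle b\delta_e,\delta_e\rangle$.

\subsubsection{Finite approximations}
Let $\Lambda_n$ be a directed graph on $n$ vertices, with edges labelled
by $\Sigma$. Assume that at most one edge of each label enters, and at
most one leaves, each vertex. The sequence $(\Lambda_n)$ is a \emph{sofic
approximation} if, for every $R$, the ball of radius $R$ around all but
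$o(n)$ vertices is isomorphic, with its root and labels, to the ball
around $e$ in the Cayley graph with edges $y\to gy$.

Let $A_n\delta_y=\sum a_g\delta_{gy}$, the sum being over the edges
leaving $y$. Then $X_n=A_n+V_n$ converges in $\star$--distribution to $x$.

Quotients of $\Gamma$ by a decreasing chain of normal subgroups of finite
index with trivial intersection correspond to periodic boundary
conditions. F\o lner subsets of an amenable group correspond to open
boundary conditions. These two cases turn out to be the extreme ones.

\begin{theorem}\label{theo:groups}
For every sofic approximation and every $z\in\C$, almost surely all limit
points of $\frac1n\log|\det(X_n-z)|$ lie between
$$U(z)=\inf_{\chi\in\Hom(\Gamma,\R)}\ell_0(x_\chi-z)
\qquad\text{and}\qquad\ell_0(x-z).$$
Moreover:
\begin{enumerate}
\item for quotients by normal subgroups the limit is $\ell_0(x-z)$, and
$\mu_{X_n}\to\mu_x$ almost surely;
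\item for F\o lner subsets the limit is $U(z)$, and
$\mu_{X_n}\to\frac1{2\pi}\nabla^2U$ almost surely;
\item if $\Hom(\Gamma,\R)=0$, then every sofic approximation gives a
reasonable sequence.
\end{enumerate}
\end{theorem}
\begin{proof}
By (\ref{eq:selfaveraging}) it is enough to consider expectations. The
upper bound is (\ref{eq:usc}). In case (1) right translations act
transitively, so Theorem \ref{theo:main} applies. In case (2) we conjugate
$X_n$ by $\diag(e^{\chi(y)})$. This yields an approximation of $x_\chi$
with the same eigenvalues, so (\ref{eq:usc}) improves the upper bound to
$U(z)$. In view of Lemma \ref{lem:potentials}, it remains to prove that
for every sofic approximation
$$u:=\liminf_n\E\ell_0(X_n-z)\geq U(z).$$
Pass to a subsequence along which the lower limit is attained. Fix
$\eps\leq\eps_0$ and take $h=h^{(n)}$ from
Theorem \ref{theo:estimate}(2).

{\bf A local limit of $h$.}
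Let $o$ be a uniformly distributed vertex of $\Lambda_n$. For each
$g\in\Gamma$ the vertex $go$ is defined with probability tending to one.
Put $H^{(n)}(g)=h_{go}-h_o$.

For $g\in\Sigma$ the positive part of $H^{(n)}(g)$ has bounded mean, by
Lemma \ref{lem:gradient}. Every element of $\Gamma$, and also its inverse,
is a product of elements of $\Sigma$. Summing increments along the
corresponding paths shows that for each $g$ the mean of $|H^{(n)}(g)|$ is
bounded, once we discard an event of probability $o(1)$.

Along a further subsequence, $H^{(n)}$ therefore converges in law to a
random function $H:\Gamma\to\R$ with $H(e)=0$ and $\E|H(g)|<\infty$. The
vertex $yo$ is asymptotically uniform, so $(H(gy)-H(y))_{g}$ has the same
law as $H$ for every $y$. It follows that
$$\chi(g)=\E H(g)$$
is a homomorphism.

Let $H_1,H_2,\dots$ be independent copies of $H$, independent of $v$. The
group acts on the joint probability space by the shifts just described,
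and we work in the resulting crossed product. Let $p_{i,r}$ be the
projection onto the span of those $\delta_y$ for which
$|H_i(gy)-H_i(y)|\leq r$ for all $g\in\Sigma$. The operator
$e^{H_i}(x-z)e^{-H_i}p_{i,r}$ is bounded and equivariant, because its
entries involve only increments of $H_i$.

For all but countably many $r$, this operator is the limit in expected
$\star$--moments of the uniformly bounded matrices obtained from
$e^h(X_n-z)e^{-h}$ by the same truncation of columns. By
(\ref{eq:compression}) and the choice of $h$,
\begin{equation}\label{eq:onecopy}
\ell_\eps\big(e^{H_i}(x-z)e^{-H_i}p_{i,r}\big)\leq u+\omega(\eps).
\end{equation}

{\bf Averaging the copies.}
Given $m$, choose such an $r$ so large that $p=p_{1,r}\cdots p_{m,r}$ has
trace at least $1-1/m$. For $\lambda\in\C^m$ let
$$M(\lambda)=e^{\sum\lambda_iH_i}(x-z)e^{-\sum\lambda_iH_i}\,p .$$
This is an entire function with values in the crossed product. By
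(\ref{eq:subharmonic}), $\ell_\eps(M(\lambda))$ is subharmonic on complex
lines. It does not depend on $\operatorname{Im}\lambda$, because changing
the imaginary part conjugates $M(\lambda)$ by a diagonal unitary which
fixes $\delta_e$. Hence it is convex on $\R^m$. By (\ref{eq:onecopy}) and
(\ref{eq:compression}), the operator $M_m=M(\frac1m,\dots,\frac1m)$
satisfies $\ell_\eps(M_m)\leq u+\omega(\eps)$.

Put $\bar H=\frac1m\sum_{i\leq m}H_i$. Let $q_m\leq p$ retain only those
$\delta_y$ for which $|\bar H(gy)-\bar H(y)-\chi(g)|\leq1$ for all
$g\in\Sigma$. The operators $M_mq_m$ are uniformly bounded. By the law of
large numbers they converge to $x_\chi-z$ in $L^2(\phi)$. Consequently
$$U(z)\leq\ell_\eps(x_\chi-z)=\lim_m\ell_\eps(M_mq_m)\leq u+\omega(\eps).$$
Now let $\eps\to0$.
\end{proof}

\begin{remark}
Part (2) is a nonnormal, disordered counterpart of the theorem of Li and
Thom \cite{LT} on F\o lner truncations of positive operators. Convexity of
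Fuglede--Kadison determinants under twisting by real characters is known
from the work of Liu \cite{Liu}.
\end{remark}

\subsubsection{The amoeba formula}

\begin{corollary}
Let $\Gamma$ be amenable and let the law of the entries of $v$ be rotation
invariant. For $\kappa>0$ let $\nu_\kappa$ be the limiting eigenvalue
distribution of $A_n+\kappa V_n$ on F\o lner subsets. As $\kappa\to0$, the
measures $\nu_\kappa$ converge weakly to the probability measure with
logarithmic potential $\inf_\chi\ell_0(a_\chi-z)$. For $\Gamma=\Z^d$ this
potential is (\ref{eq:amoeba}).
\end{corollary}
\begin{proof}
For $\eps>0$ the function $\ell_\eps(a_\chi+\kappa v-z)$ of $\kappa\in\C$
is continuous, subharmonic and radial. So it decreases to
$\ell_\eps(a_\chi-z)$ as $\kappa\downarrow0$. Take the infimum over $\eps$
and $\chi$. By Theorem \ref{theo:groups}(2), the potential of $\nu_\kappa$
decreases almost everywhere to $\inf_\chi\ell_0(a_\chi-z)$, and
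Lemma \ref{lem:potentials} applies. On $\Z^d$ the Fourier transform
identifies $\ell_0(a_\chi-z)$ with the integral in (\ref{eq:amoeba}).
\end{proof}

\section{Discrete noise}
\label{sec:discrete}

\subsection{Two counterexamples}
Homogeneity is not sufficient without noise. Let $s,t$ be the standard
generators of the integer Heisenberg group and let $a=(1-s)t$. Then
$\ell_0(a)=0$, so $\mu_a\neq\delta_0$. Reduce the group modulo a prime
$p$. In each irreducible representation of dimension $p$, the element $a$
is a weighted cyclic shift with one vanishing weight, and is nilpotent.
These representations make up a proportion $1-1/p$ of the regular
representation. Hence the eigenvalue distributions converge to $\delta_0$.

It is also not sufficient that the laws of the entries converge to a
regular law. Take a weighted cyclic shift with independent weights, each
equal to zero with probability $n^{-1/2}$ and otherwise uniform on the
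unit circle. This matrix is homogeneous and converges to a Haar unitary,
but it is nilpotent with probability tending to one.

\subsection{Bernoulli potentials}
Neither example involves a fixed nondegenerate law with atoms. For such
laws a determinant can vanish with positive probability, and
Lemmas \ref{lem:negative} and \ref{lem:concentration} fail. These lemmas
are the only probabilistic input to Theorem \ref{theo:estimate}. We expect
that on cubic tori the conclusion survives.

\begin{conjecture}
For $\Gamma=\Z^d$ and the quotients $(\Z/L\Z)^d$, the eigenvalue
distribution of $A_n+V_n$ converges in probability to the Brown measure of
$x$ for every compactly supported law of the potential.
\end{conjecture}

\end{document}
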